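\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\E}{\mathbb E}
\DeclareMathOperator{\ex}{ex}
\newcommand{\Term}{\mathsf T}
\newcommand{\gap}{\mathsf{gap}}
\newcommand{\cone}{c_1^+}
\newcommand{\cF}{\mathcal F}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\epsilon}

\title{Flow-Cut Gaps and Clique-Sums in Minor-Free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gupta, Newman, Rabinovich, and Sinclair conjectured that the multi-commodity flow-cut gap is bounded on every family of graphs that excludes a fixed minor. For planar networks whose terminals are covered by $\gamma$ faces, Krauthgamer, Lee, and Rika (2019) proved a bound of $O(\log\gamma)$, and Filtser (2020) improved it to $O(\sqrt{\log\gamma})$. OpenAI (2026) then obtained a constant bound for all planar graphs, for bounded treewidth, and for almost-embeddable graphs. These results do not pass to clique-sums, and for a general excluded minor the best bound for $k$ terminals has remained Rao's $O(\sqrt{\log k})$, from 1999.

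We prove that the gap is $O(1)$ whenever the excluded minor can be drawn with at most one crossing. In particular, excluding either one of $K_5$ and $K_{3,3}$ suffices. For an arbitrary excluded minor, we prove that the gap is $O((\log k\,\log\log k)^{1/3})$. Both results rest on a theorem that reduces $\ell_1$ embedding, for tree decompositions with bounded adhesion and bags of any size, to separating the pairs that share a bag. The full conjecture remains open.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

We give new upper bounds on the flow-cut gap of graphs that exclude a fixed minor. They come from embeddings into $\ell_1$, so we begin with the notation for these.

Let $G$ be a finite connected graph with edge lengths $\ell:E(G)\to\R_+$, shortest-path distance $d_{G,\ell}$, and terminals $\Term\subseteq V(G)$. Following \cite{KLR19}, write $\cone(G,\ell;\Term)$ for the least $D\ge1$ such that some $1$-Lipschitz map $F:V(G)\to\ell_1$ satisfies
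\[
 \|F(x)-F(y)\|_1\ge d_{G,\ell}(x,y)/D\qquad\text{for all }x,y\in\Term .
\]
Let $\cone(G;\Term)$ be the supremum over $\ell$. We omit $\Term$ when it equals $V(G)$, and for a family $\cF$ we put $\cone(\cF)=\sup_{G\in\cF}\cone(G)$. The family of graphs with no $H$ minor is denoted by $\cF_H$.

With $k$ terminals, the worst value of $\cone(G;\Term)$ over all graphs is $\Theta(\log k)$ \cite{AR98,LLR95}. On $\cF_H$ it is $O_H(\sqrt{\log k})$ \cite{Rao99}, and the GNRS conjecture \cite{GNRS04} asserts that $\cone(\cF_H)<\infty$ for every $H$.

Planar graphs have received the most attention. If one face contains all the terminals, then $\cone(G;\Term)=1$ \cite{OS81}. If $\gamma>1$ faces cover them, the main theorem of Krauthgamer, Lee, and Rika \cite{KLR19} gives $O(\log\gamma)$, which Filtser \cite{Fil20} lowered to $O(\sqrt{\log\gamma})$. Two recent manuscripts remove the dependence on $\gamma$ and go further.

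\begin{theorem}[OpenAI \cite{OAIa,OAIb}]\label{thm:oai}
The quantity $\cone(\cF)$ is finite when $\cF$ is the family of planar graphs, of graphs of treewidth at most $q$, or of $q$-almost-embeddable graphs, for any fixed $q$.
\end{theorem}

Here a graph is \emph{$q$-almost-embeddable} if, once at most $q$ apex vertices are deleted, it consists of a graph on a surface of Euler genus at most $q$ and at most $q$ vortices of width at most $q$. This third case is derived in \cite{OAIa} from the first two, using a reduction of Lee and Sidiropoulos \cite{LS09}.

Every graph in $\cF_H$ is a clique-sum of almost-embeddable graphs \cite{RS03}. The manuscripts \cite{OAIa,OAIb} leave such sums open, and to our knowledge Rao's bound is the best one known even for $H=K_5$. Our first result extends the constant bound from planar graphs to this family and others.

\begin{theorem}\label{thm:one}
If $H$ can be drawn in the plane with at most one crossing, then $\cone(\cF_H)<\infty$. In particular, this holds for $H=K_5$ and for $H=K_{3,3}$.
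\end{theorem}

Our second result improves on Rao's bound for every excluded minor.

\begin{theorem}\label{thm:all}
For every graph $H$, every $G\in\cF_H$, and every set $\Term$ of $k\ge4$ terminals,
\[
 \cone(G;\Term)\le O_H\big((\log k\,\log\log k)^{1/3}\big).
\]
\end{theorem}

Both proofs use Theorem~\ref{thm:oai} as a black box. They fall short of the GNRS conjecture, which we do not prove even for $H=K_6$. Remark~\ref{rem:open} describes what is missing.

\subsection{The flow-cut gap}

Give capacities to the edges of $G$ and demands to pairs of terminals. The \emph{concurrent flow} value is the largest $\lambda$ for which $\lambda$ times every demand can be routed at once within the capacities. The \emph{sparsest cut} value is the least ratio, over all cuts, of the capacity crossing the cut to the demand it separates. Let $\gap(G;\Term)$ be the supremum, over capacities and demands, of the second value divided by the first. It is known that $\gap(G;\Term)=\cone(G;\Term)$ \cite{AR98,LLR95,GNRS04}, so our theorems can be restated as follows.

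\begin{corollary}
If $G\in\cF_H$ has $k\ge4$ terminals, then $\gap(G;\Term)\le O_H((\log k\,\log\log k)^{1/3})$. If $H$ can be drawn with at most one crossing, then $\gap(G;\Term)\le O_H(1)$.
\end{corollary}

\subsection{Gluing along small separators}

From now on $V=V(G)$ and $d=d_{G,\ell}$. Edges of length zero can be contracted, so we take $d$ to be a metric. An \emph{$\ell_1$-pseudometric} on $V$ is a nonnegative combination of cut pseudometrics, or equivalently the pullback of the distance under a map into $\ell_1$. These form a closed convex cone, so they are preserved by expectations and limits.

We say that $d$ is \emph{$\beta$-padded}, where $\beta\ge1$, if for every $\Delta>0$ there is a random partition of $V$ into sets of diameter at most $\Delta$ such that each closed ball $B(x,\Delta/\beta)$ lies in a single part with probability at least $1/2$. Every metric on a graph in $\cF_H$ is $O_H(1)$-padded \cite{KPR93,Rao99}.

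Our tree decompositions are rooted and have nonempty bags $B_t$. Let $A_t$ be the intersection of $B_t$ with the bag of its parent. At the root, let $A_t$ consist of one arbitrary vertex of $B_t$. The \emph{adhesion} is $\max_t|A_t|$. We write
\[
 r_t(x)=d(x,A_t).
\]
The \emph{torso} at $t$ is $G[B_t]$ with $A_t$, and $A_c$ for every child $c$, completed to cliques. The common tool behind our two theorems is the following.

\begin{theorem}\label{thm:glue}
Suppose that $d$ is $\beta$-padded and that $G$ has a tree decomposition of adhesion at most $q$. Let $D\ge1$, and suppose that an $\ell_1$-pseudometric $\nu\le Dd$ on $V$ satisfies
\begin{equation}\label{eq:bag}
 \nu(x,y)\ge\min\{d(x,y),r_t(x)\}\qquad\text{for every node $t$ and all }x,y\in B_t .
\end{equation}
Then $\cone(G,\ell)\le O_{q,\beta}(D)$.
\end{theorem}

The method comes from the bounded-treewidth manuscript \cite{OAIb}. From there we take the lists of ``particles'', their averaging update and its quadratic invariant, the form of the noise, the height-gap test, and the idea of maintaining a bounded list of reservations. Gluing consistent local laws along a tree decomposition goes back to \cite{CKR10}.

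The bags in \cite{OAIb} have bounded size and ours do not, so we give a complete proof. It departs from \cite{OAIb} in two further respects. Our gluing remembers which particle produced a cut, so a monotonicity argument replaces the Markov flow theorem of \cite{CKR10}. Also, one explicit reservation rule replaces two schedules and a compactness argument. Sections~\ref{sec:three} and~\ref{sec:all} then supply the separation \eqref{eq:bag} inside large bags.

\section{Reduction to pairs in a common bag}\label{sec:glue}

We first outline the proof of Theorem~\ref{thm:glue}. A bounded list of Lipschitz functions is carried down the tree, and their level sets provide the cuts on each bag. If two functions order $A_t$ in the same way, they can be replaced by their average plus and minus a noise that vanishes on $A_t$. This does not change the cuts seen on $A_t$, and the Lipschitz constants stay bounded however often it is done.

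A later average could erase the noise before it separates anything. We therefore reserve the two functions for a while. The main step is to show that a bounded number of simultaneous reservations is enough for all pairs.

Write $s\preceq t$ if $s$ is an ancestor of $t$ or equals $t$, and let $V_t$ be the union of the bags in the subtree of $t$. Every path from $V_t$ to a vertex not in $V_t\setminus A_t$ meets $A_t$. Consequently,
\begin{equation}\label{eq:sep}
 r_s(x)=\min_{b\in A_t}\{r_s(b)+d(b,x)\}\ge r_t(x)\qquad(s\preceq t,\ x\in V_t).
\end{equation}

\subsection{Random partitions, particles, and gluing}

We start with a standard localized form of Rao's random functions \cite{Rao99}.

\begin{lemma}\label{lem:noise}
Let $d$ be $\beta$-padded, let $\emptyset\ne A\subseteq V$ and $r=d(\cdot,A)$, and let $j\ge1$ be an integer. There is a random $1$-Lipschitz function $\phi=\sum_\kappa\lambda_\kappa h_\kappa$ that vanishes on $A$ and has the following properties. Given the random functions $h_\kappa$, the $\lambda_\kappa$ are independent and uniform in $[0,1]$. For each $x\notin A$, with probability at least $1/2$, some $h_\kappa$ vanishes outside $B(x,2^{-j}r(x))$ and satisfies $h_\kappa(x)\ge2^{-j}r(x)/(12\beta)$.
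\end{lemma}

\begin{proof}
For each integer $i$, take a padded partition with $\Delta=2^{i-j}$. For each of its parts $S$, put
\[
 h_{i,S}(v)=\tfrac16\min\big\{d(v,V\setminus S),\ (r(v)-2^{i-1})_+,\ (2^{i+2}-r(v))_+\big\}.
\]
For fixed $i$, the sum $\sum_S\lambda_{i,S}h_{i,S}$ is $\frac16$-Lipschitz, because its values at points $v,w$ of different parts both lie in $[0,d(v,w)/6]$. At most three of these sums are nonzero at any point, so $\phi$ is $1$-Lipschitz. If $2^i\le r(x)<2^{i+1}$ and $B(x,2^{i-j}/\beta)\subseteq S$, then $h_{i,S}$ has the required properties.
\end{proof}

We call $\phi$ a \emph{noise of depth $j$ for $A$}.

\subsubsection{Particles}

For $h:V\to\R$, write $d_h(x,y)=|h(x)-h(y)|$. A \emph{list} is a tuple $f=(f_1,\dots,f_N)$ of such functions, called \emph{particles}, and $d_f=\sum_id_{f_i}$. Put $w_p=p(2N+1-p)$ and define the \emph{excess}
\[
 \ex_f(x,y)=\max_{I\subseteq[N]}\Big(\sum_{i\in I}d_{f_i}(x,y)-w_{|I|}\,d(x,y)\Big)\ge0 .
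\]
Thus $d_f\le w_Nd+\ex_f$. A list is \emph{admissible} if its excess is identically zero.

\begin{lemma}\label{lem:excess}
Let $g$ be obtained from $f$ by changing two particles $i\ne j$, and put $\bar d=\frac12(d_{f_i}+d_{f_j})$.
\begin{enumerate}
\item If $g_i,g_j=\frac12(f_i+f_j)\pm\phi$, then $\ex_g\le\ex_f+2(d_\phi-d)_+$.
\item If $g_i=g_j=h$ and $d_h\le\max\{\bar d,d\}$, then $\ex_g\le\ex_f$.
\end{enumerate}
\end{lemma}

\begin{proof}
Evaluate everything at a fixed pair $x,y$. We claim that the excess does not increase if
\[
 d_{g_i}+d_{g_j}\le2\max\{\bar d,d\}\qquad\text{and}\qquad d_{g_i},d_{g_j}\le\bar d+d .
\]
Let $|I|=p$ and $I_0=I\setminus\{i,j\}$. If $I$ contains exactly one of $i,j$, average the old bounds for $I_0$ and $I_0\cup\{i,j\}$. This bounds the new sum over $I$ by
\[
 \tfrac12(w_{p-1}+w_{p+1})d+\ex_f+d=w_pd+\ex_f .
\]
If $I$ contains both, then either its sum has not increased, or it is at most $w_{p-2}d+\ex_f+2d\le w_pd+\ex_f$. This proves the claim, and with it (2).

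When $d_\phi\le d$, part (1) follows from the claim and the identity $|a+b|+|a-b|=2\max\{|a|,|b|\}$. In general, truncating $\phi(x)-\phi(y)$ to $[-d,d]$ changes each of the two differences by $(d_\phi-d)_+$.
\end{proof}

\subsubsection{Gluing}

Two particles are \emph{aligned} on $A$ if both are nondecreasing along some ordering of $A$. Any $|A|!+1$ particles include an aligned pair. An \emph{update at $t$ with noise $\phi$}, where $\phi$ vanishes on $A_t$, replaces two particles $f_i,f_j$ aligned on $A_t$ by $\frac12(f_i+f_j)\pm\phi$. A \emph{scheme} assigns to each node $t$ a list $f^t$, obtained from the list of its parent by at most one update at $t$. The root starts from the zero list.

\begin{lemma}\label{lem:scheme}
For every scheme there is an $\ell_1$-pseudometric $\mu$ on $V$ with the following properties.
\begin{enumerate}
\item On each bag $B_t$ we have $\mu=d_{f^t}$.
\item Suppose that $t\preceq u$ and that the particle $h=f^t_i$ is not updated at any node $v$ with $t\prec v\preceq u$. Then for $x\in B_u$ and $y\notin V_t\setminus A_t$,
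\[
 \mu(x,y)\ge\tfrac12\min_{b\in A_t}|h(x)-h(b)| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R$ exceed three times the largest absolute value of any particle. A \emph{state} is a point of $\Omega=[N]\times[-R,R]$, which carries counting measure times Lebesgue measure. At node $t$, the state $(i,\tau)$ defines the set $\{v\in B_t:f^t_i(v)>\tau\}$. Its intersection with $A_t$ is the \emph{trace} of the state.

Fix an ordering of $A_t$. Among functions that are nondecreasing along it, the length of the set of thresholds producing a given trace depends affinely on the function. An update at $t$ therefore preserves, for each trace, its total measure over the two updated indices.

Choose a uniform state $\omega_t$ at the root and proceed downward. Suppose the parent of $t$ has state $(i,\tau)$, and its set meets $A_t$ in $Q$. Choose $\omega_t$ uniformly among the states with trace $Q$ and index $i$, except that if $i$ is one of the two indices updated at $t$, both of them are allowed. By the previous paragraph, every $\omega_t$ is uniform on $\Omega$. The resulting sets agree on intersections of bags, so they define a random set $S\subseteq V$. Let $\mu(x,y)$ be $2RN$ times the probability that $S$ separates $x$ from $y$. Then (1) holds.

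For (2), let $E_v$ be the operator that averages a function on $[-R,R]$ over each of the intervals into which the values $h(A_v)$ cut it. Let $t=t_0,t_1,\dots,t_l=u$ be the path from $t$ to $u$, and put
\[
 \psi=E_{t_0}E_{t_1}\cdots E_{t_l}\mathbf 1_{\{\tau<h(x)\}} .
\]
Condition on all states outside the subtree of $t$, on $\omega_t$ having index $i$, and on its trace. This determines whether $y\in S$. The threshold of $\omega_t$ is uniform on the interval corresponding to the trace, and the value of $\psi$ on that interval is the conditional probability that $x\in S$. Hence $\mu(x,y)\ge\int\min\{\psi,1-\psi\}$.

Each $E_v$ preserves integrals and monotonicity. So $\psi$ is nonincreasing, and
\[
 \int_{\tau<h(x)}(1-\psi)=\int_{\tau>h(x)}\psi .
\]
Put $g=\min_{b\in A_t}|h(x)-h(b)|$, and assume $g>0$. The function $\psi$ has a constant value $p$ on $(h(x)-g,h(x)+g)$, so the two integrals above are at least $g\max\{p,1-p\}\ge g/2$. If $p\ge1/2$, then $\min\{\psi,1-\psi\}=1-\psi$ to the left of $h(x)$. Otherwise $\min\{\psi,1-\psi\}=\psi$ to the right of $h(x)$. In both cases $\mu(x,y)\ge g/2$.
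\end{proof}

\subsection{Reservations}

\begin{proposition}\label{prop:skeleton}
Suppose that $d$ is $\beta$-padded and the adhesion is at most $q$. There is an $\ell_1$-pseudometric $\mu\le O_{q,\beta}(1)\,d$ such that the following hold at every node $t_0$.
\begin{enumerate}
\item[(a)] If $x\in V_{t_0}$ and $y\notin V_{t_0}\setminus A_{t_0}$, then $\mu(x,y)\ge r_{t_0}(x)$.
\item[(b)] If $x,y$ share a bag in the subtree of $t_0$ and $\max\{r_{t_0}(x),r_{t_0}(y)\}\le d(x,y)/10$, then $\mu(x,y)\ge\max\{r_{t_0}(x),r_{t_0}(y)\}$.
\end{enumerate}
\end{proposition}

We may assume that $q\ge2$. For every subset of size one or two of each bag, attach to its node a new leaf with that subset as its bag. Set
\[
 m=2q^2,\qquad N=2m+q!,\qquad c_0=\frac{2^{-14}}{q\beta},\qquad \e=\frac{c_0}{8w_N},\qquad \Theta=\frac{20}{\e}.
\]
For $s\preceq t$, the \emph{signature of $s$ at $t$} is
\[
 \Sigma_t(s)=\big\{(a,b,\theta):\ a,b\in A_t,\ a\ne b,\ \theta\in\{\tfrac12,\Theta\},\ r_s(a)\le\theta\,d(a,b)\big\}.
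\]
Call nodes closer to the root \emph{older}. By \eqref{eq:sep}, older nodes have smaller signatures under inclusion, so at most $m$ different signatures occur at $t$. The signature $\Sigma_t(t)$ is \emph{full}, meaning that it contains every possible triple.

We define the nodes \emph{live at $t$} from the top down. The candidates are $t$ and the nodes live at its parent. Among candidates with the same signature at $t$, only the oldest is live. Thus at most $m$ nodes are live at $t$, the root is always live, and a node that dies never returns. Moreover, the youngest live node has the full signature.

Now build a random scheme. If $t$ is live at itself, choose two particles that are aligned on $A_t$ and are not reserved by another node live at $t$. The choice of $N$ makes this possible. Update them with a fresh noise
\[
 \phi_t=\tfrac12(\lambda r_t+\phi),
\]
where $\lambda$ is uniform in $[0,1]$ and $\phi$ is an independent noise of depth $5$ for $A_t$. The node $t$ \emph{reserves} these two particles wherever it is live.

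By Lemma~\ref{lem:excess}, every list is admissible, so every particle is $w_N$-Lipschitz. Let $\mu_0$ be the expectation of the pseudometric from Lemma~\ref{lem:scheme}. Then $\mu_0\le w_Nd$ on every edge, and hence on all pairs.

Fix $t_0,x,y$ as in (a) or (b). Let $X=\{x\}$ in case (a), and $X=\{x,y\}$ in case (b). All nodes considered below lie on a fixed path that starts at the root, passes through $t_0$, and ends at an added leaf with bag $X$. Along it,
\[
 \rho_t=\max_{v\in X}r_t(v)
\]
is nonincreasing and ends at zero. We may assume that $\rho_{t_0}>0$.

Let $s\preceq t$ and $t_0\preceq t$, with $\rho_t>0$. A \emph{witness against $s$ at $t$} is a pair $a,b\in A_t$ such that
\[
 d(a,X)\le\rho_t,\qquad r_s(a)\ge\rho_s-\rho_t,\qquad \rho_t/10<d(a,b)<2r_s(a).
\]
If there is no witness, $s$ is \emph{good at $t$}. A node with the full signature is good. A \emph{success} is a triple $s\preceq t\prec t'$ such that $s$ is good at $t$, $s$ is live at the parent of $t'$, and $\rho_{t'}\le\e\rho_t$.

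\begin{lemma}\label{lem:success}
If $(s,t,t')$ is a success, then $\mu_0(x,y)\ge c_0\rho_t/4$.
\end{lemma}

\begin{proof}
In case (a), put $Y=A_t$. In case (b), name the points so that $r_s(x)=\rho_s$, and put $Y=\{y\}$. We claim that every $b\in Y$ satisfies
\begin{equation}\label{eq:alt}
 d(x,b)\ge\rho_s/20\qquad\text{or}\qquad r_s(x)-r_s(b)\ge\rho_t/2 .
\end{equation}
Let $a$ be a point of $A_t$ nearest to $x$. It meets the first two requirements for a witness. Since $s$ is good, every $b\in A_t$ is either \emph{near}, with $d(a,b)\le\rho_t/10$, or \emph{far}, with $d(a,b)\ge2(\rho_s-\rho_t)$.

In case (a), the claim is immediate if $\rho_s\le20\rho_t$. Otherwise every far point has $d(x,b)\ge2\rho_s-3\rho_t>\rho_s$. The minimum in \eqref{eq:sep} is then attained at a near point, and so $r_s(x)-r_s(b)\ge\frac45\rho_t$ for every near point $b$.

In case (b), we have $d(x,y)\ge10\rho_t$, so a point of $A_t$ nearest to $y$ is far. Hence $d(x,y)\ge2\rho_s-4\rho_t$, and these two inequalities give $d(x,y)\ge\rho_s$. This proves \eqref{eq:alt}.

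Let $h=\bar f+\phi_s$ be the first particle reserved by $s$. Condition on $\bar f$ and on the functions $h_\kappa$ in $\phi_s$. With probability at least $1/2$, the event of Lemma~\ref{lem:noise} holds for $x$. On this event, \eqref{eq:alt} shows that each difference $h(x)-h(b)$, for $b\in Y$, is an affine function of independent uniform variables with some coefficient at least $\alpha=\rho_t/(768\beta)$. Its absolute value is therefore below $\alpha/(4q)$ with conditional probability at most $1/(2q)$. A union bound gives
\[
 \E\min_{b\in Y}|h(x)-h(b)|\ge\frac{\alpha}{16q}\ge c_0\rho_t .
\]

Let $u$ be the parent of $t'$. The particle $h$ is not updated after $s$, up to and including $u$. Each point of $X$ is within $\e\rho_t$ of $A_{t'}\subseteq B_u$. Move the points of $X$ into $B_u$, and recall that both $h$ and $\mu_0$ are $w_N$-Lipschitz. In case (a), Lemma~\ref{lem:scheme}(2) gives
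\[
 \mu_0(x,y)\ge\tfrac12(c_0-w_N\e)\rho_t-w_N\e\rho_t .
\]
In case (b), Lemma~\ref{lem:scheme}(1) gives $\mu_0(x,y)\ge(c_0-4w_N\e)\rho_t$. Both bounds are at least $c_0\rho_t/4$.
\end{proof}

\begin{lemma}\label{lem:persist}
There is a success with $\rho_t\ge\e^{4m+4}\rho_{t_0}$.
\end{lemma}

\begin{proof}
Suppose not. Write $t^+$ for the node after $t$ on the path. Call the nodes live at $t_0$ \emph{old}, and the nodes strictly below $t_0$ \emph{young}. For $t\succeq t_0$ with $\rho_t\ge\e^{4m+4}\rho_{t_0}$, we have
\begin{align}
 \rho_{t^+}&>\e\rho_t,\label{eq:nojump}\\
 \rho_{t^+}&>\e\rho_s\qquad\text{for every young $s$ live at $t$.}\label{eq:young}
\end{align}
Indeed, the youngest node live at $t$ is good at $t$, which gives \eqref{eq:nojump}. If \eqref{eq:young} failed, $(s,s,t^+)$ would be a success.

For $i=1,\dots,m$, consider the segment of the path on which $\e^{4i+4}\rho_{t_0}<\rho_t\le\e^{4i}\rho_{t_0}$. At most $m-1$ old nodes ever die, so throughout one of these segments the same old nodes are live. Fix this segment, put $R=\e^{4i}\rho_{t_0}$, and let $s_0$ be the youngest of those old nodes. By \eqref{eq:nojump}, the segment is nonempty and its first node $t_1$ has $\rho_{t_1}>\e R$.

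Call a node $u$ of the segment \emph{early} if $\rho_u>\e^3R$. The node $s_0$ is not good at any early $u$, since otherwise $s_0$, $u$, and the first node after the segment would form a success. As the youngest node live at $t_1$ is good, some young node is live at $t_1$. Let $s$ be the oldest such node.

We show by induction that $s$ is live at every early node. Let $u$ be early and after $t_1$, with $s$ live at its parent. Every candidate at $u$ that is older than $s$ is at least as old as $s_0$. It therefore suffices to prove that $\Sigma_u(s)\ne\Sigma_u(s_0)$.

Let $a,b$ be a witness against $s_0$ at $u$, so that $(a,b,\frac12)\notin\Sigma_u(s_0)$. We are done if $r_s(a)\le d(a,b)/2$, so assume otherwise. By \eqref{eq:young}, $r_s(a)\le\rho_s+\rho_u\le2\rho_u/\e$, and hence $d(a,b)<4\rho_u/\e$. Since $d(a,b)>\rho_u/10$ and $\rho_u\le\e^4\rho_{t_0}$, we obtain
\[
 r_s(a)\le\frac{2\rho_u}{\e}<\Theta\,d(a,b)<\frac{80\rho_u}{\e^2}<\rho_{t_0}-\rho_u\le r_{s_0}(a).
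\]
Thus $(a,b,\Theta)$ lies in $\Sigma_u(s)$ but not in $\Sigma_u(s_0)$, which completes the induction.

The last early node $u$ satisfies $\rho_{u^+}\le\e^3R<\e\rho_{t_1}\le\e\rho_s$. This contradicts \eqref{eq:young}.
\end{proof}

The two lemmas prove Proposition~\ref{prop:skeleton}, with $\mu=4c_0^{-1}\e^{-4m-4}\mu_0$.

\subsection{From bags to all pairs}

\begin{proof}[Proof of Theorem~\ref{thm:glue}]
Take $\mu$ from Proposition~\ref{prop:skeleton} and put $\sigma=\nu+3D\mu$. Then $\sigma\le CDd$ for some $C=C(q,\beta)$.

First let $x,y\in B_t$ be distinct, and write $\rho_s=\max\{r_s(x),r_s(y)\}$ for $s\preceq t$. At the root, $\rho_s\ge d(x,y)/2$. Let $s\preceq t$ be the last node with $\rho_s\ge d(x,y)/10$. If $s=t$, then \eqref{eq:bag} gives $\nu(x,y)\ge d(x,y)/10$.

Otherwise let $s'$ be the next node toward $t$. Part (b) of the proposition gives $\rho_{s'}\le\mu(x,y)$. Choose $x',y'\in A_{s'}\subseteq B_s$ within $\rho_{s'}$ of $x,y$. By \eqref{eq:bag} at $s$, we have $\nu(x',y')\ge d(x,y)/10-\rho_{s'}$, and so
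\[
 \nu(x,y)\ge d(x,y)/10-(2D+1)\mu(x,y).
\]
In either case, $d(x,y)\le10\sigma(x,y)$.

Now let $x,y$ be arbitrary, and let $t$ be the least common ancestor of the highest nodes whose bags contain them. If $x\notin B_t$, then for some child $c$ of $t$ the set $V_c\setminus A_c$ contains $x$ but not $y$. Part (a) then provides $x'\in A_c\subseteq B_t$ with $d(x,x')\le\mu(x,y)$. If $x\in B_t$, take $x'=x$. Choose $y'$ in the same way. Then
\[
 d(x,y)\le10\sigma(x',y')+2\mu(x,y)\le10\sigma(x,y)+(20CD+2)\mu(x,y)\le O(C)\,\sigma(x,y).\qedhere
\]
\end{proof}

\section{Sums along triangles}\label{sec:three}

We now prove Theorem~\ref{thm:one}. The relevant structure theorem is the following.

\begin{theorem}[Robertson and Seymour \cite{RS93}]\label{thm:rs93}
If $H$ can be drawn with at most one crossing, there is $w$ such that every graph in $\cF_H$ has a tree decomposition of adhesion at most $3$ in which each torso is planar or has treewidth at most $w$.
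\end{theorem}

We cannot simply embed each torso and add the results, because an edge would be charged by all the torsos above it. Instead, an embedding of the torso will take the place of two particles. We then turn it back into two particles on each triangle leading to a child.

\subsection{Embeddings with a tight edge}

Planar graphs are closed under identifying an edge of one graph with an edge of another, and so are graphs of treewidth at most $w$. This closure strengthens Theorem~\ref{thm:oai} at no cost. Arguments of this kind are familiar from work on $2$-sums and recursive graphs \cite{CJLV08,LR10,LP13}.

\begin{lemma}\label{lem:tight}
Let $\cF$ be closed under identifying edges, with $\cone(\cF)\le D$. Let $\Gamma\in\cF$ have nonnegative lengths and shortest-path distance $\delta$, and let $ac$ be an edge. There is an $\ell_1$-pseudometric $\eta$ with $\delta/D\le\eta\le\delta$ and $\eta(a,c)=\delta(a,c)$.
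\end{lemma}

\begin{proof}
We may assume that $\delta(a,c)=1$ and that each edge is a shortest path between its ends. Let $\Gamma_0=\Gamma$. Obtain $\Gamma_{j+1}$ from $\Gamma_j$ by attaching to every edge $e$ of positive length a copy of $\Gamma$, scaled by the length of $e$, with $ac$ identified with $e$. These graphs lie in $\cF$. Each attachment preserves the distances in both parts.

Take a $1$-Lipschitz embedding of $\Gamma_p$ with distortion at most $D$. Let $\lambda_j$ be the largest factor by which it multiplies the length of a positive-length edge of $\Gamma_j$. Then $1/D\le\lambda_0\le\dots\le\lambda_p\le1$, so $\lambda_{j+1}\le D^{1/p}\lambda_j$ for some $j<p$.

Restrict the embedding to the copy attached at step $j+1$ to an edge attaining $\lambda_j$. Undo the scaling of that copy and divide by $\lambda_{j+1}$. This gives $\eta$ with $\delta/D\le\eta\le\delta$ and $\eta(a,c)\ge D^{-1/p}$. Let $p\to\infty$ along a convergent subsequence.
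\end{proof}

\subsection{Extending across a bag}

Fix a decomposition of $G$ from Theorem~\ref{thm:rs93}. Let $D$ be the bound that Theorem~\ref{thm:oai} gives for both kinds of torso. We use lists of $N=7$ particles. Call a pseudometric on $V$ \emph{tame} if it is a finite convex combination of pseudometrics $d_f$ with $f$ admissible.

\begin{lemma}\label{lem:extend}
For every node $t$ and every tame $\sigma$, there is an $\ell_1$-pseudometric $\nu_t$ on $B_t$ such that:
\begin{enumerate}
\item $\nu_t=\sigma$ on $A_t$;
\item $\nu_t\le(w_N+2)d$ on every edge of the torso;
\item $\nu_t(x,y)\ge\min\{d(x,y),r_t(x)\}/D$ for all $x,y\in B_t$;
\item for each child $c$, the restriction of $\nu_t$ to $A_c$ agrees with some tame pseudometric.
\end{enumerate}
\end{lemma}

\begin{proof}
The conclusions are preserved by convex combinations, so assume that $\sigma=d_f$. Since $7>3!$, two particles are aligned on $A_t$, say $f_1$ and $f_2$. Put $M=\frac12(f_1+f_2)$ and
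\[
 d'=\max\{d_M,d\}.
\]
This is a metric on $V$. Give each torso edge inside $A_t$ the length $d_M$ between its ends, and every other torso edge the length $d'$. Let $\delta$ be the resulting distance on $B_t$. Then $\delta\ge d_M$, with equality on $A_t$. A path either reaches $A_t$ or uses only lengths that are at least $d$, so $\delta(x,y)\ge\min\{d(x,y),r_t(x)\}$.

Apply Lemma~\ref{lem:tight} to an edge joining points of $A_t$ where $M$ is least and greatest. If $|A_t|=1$, use any edge; a one-vertex torso is trivial. The remaining point of $A_t$, if there is one, lies on a $\delta$-shortest path between those two. The triangle inequality therefore forces $\eta=d_M$ on all of $A_t$. Define
\[
 \nu_t=2\eta+\sum_{i\ge3}d_{f_i}.
\]
Alignment gives $2d_M=d_{f_1}+d_{f_2}$ on $A_t$, which proves (1). On torso edges we have $\eta\le d'\le d_M+d$, which proves (2). Property (3) follows from $\eta\ge\delta/D$.

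For (4), note that $A_c$ is a clique of the torso, so $\eta\le d'$ on it. On three points, the pseudometrics bounded by $d'$ form a polytope in $\R^3$, defined by three triangle inequalities and three upper bounds. At a vertex of this polytope, either a triangle inequality is tight or all three upper bounds are. So on $A_c$, $\eta$ is a convex combination of $d'$ and of pseudometrics that embed in the line and are bounded by $d'$. This is also true when $|A_c|\le2$. It suffices to treat each term.

A line pseudometric bounded by $d'$ has the form $d_h$, and McShane's theorem extends $h$ to $V$ with $d_h\le d'$. The list $(h,h,f_3,\dots,f_7)$ is admissible by Lemma~\ref{lem:excess}(2), as required.

It remains to treat $d'$ when $A_c=\{u,v,z\}$ and $d'$ does not embed in the line on this set. Then $d'\ne d_M$ on some pair, say $d'(v,z)=d(v,z)$. Put
\[
 h=d'(u,\cdot),\qquad \phi=d(v,\cdot).
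\]
Then $d_h\le d'$ and $d_\phi\le d$ on $V$. By parts (2) and (1) of Lemma~\ref{lem:excess}, in that order, the list $(h+\phi,h-\phi,f_3,\dots,f_7)$ is admissible. Finally,
\[
 d_{h+\phi}+d_{h-\phi}=2\max\{d_h,d_\phi\}=2d'\qquad\text{on }A_c,
\]
because $d_h=d'$ on the two pairs containing $u$, and $d_\phi=d'$ on the third.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
Apply Lemma~\ref{lem:extend} from the root downward, starting with $\sigma=0$ and passing to each child the tame pseudometric from (4). The resulting $\nu_t$ agree on intersections of adjacent bags.

Represent each $\nu_t$ by a measure on subsets of $B_t$ that is invariant under complementation. By adding mass to $\emptyset$ and $B_t$, give all these measures the same total mass. On at most three points, such a measure is determined by its total mass and its pseudometric. Hence the measures of adjacent bags have the same marginal on their intersection.

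Sample a subset of the root bag, and then a subset of each $B_t$ conditionally on its intersection with $A_t$. This yields an $\ell_1$-pseudometric $\nu$ on $V$ that extends every $\nu_t$. By (2), $\nu\le(w_N+2)d$ on edges, and hence everywhere. By (3), $D\nu$ satisfies \eqref{eq:bag}. Theorem~\ref{thm:glue} completes the proof.
\end{proof}

\begin{remark}\label{rem:open}
We used only Lemma~\ref{lem:tight} about the torsos. So for any proper minor-closed family, bounded distortion for its closure under $2$-sums implies bounded distortion for its closure under $3$-sums. Two steps are missing for the full GNRS conjecture. We do not know the conclusion of Lemma~\ref{lem:tight} for almost-embeddable graphs, although the conjecture implies it. Also, our proof of Lemma~\ref{lem:extend} is specific to adhesion three.
\end{remark}

\section{General excluded minors}\label{sec:all}

To prove Theorem~\ref{thm:all}, we fix an integer $J$ and split the pairs in a bag $B_t$ into two kinds. A pair of distinct points $x,y$ is \emph{shallow} if $d(x,y)>2^{-J}r_t(x)$, and \emph{deep} otherwise. Shallow pairs involve only $J$ scales near each point. A random sum of these scales can be fed to the particles at a cost of about $\sqrt J$, independently of the total number of scales. Deep pairs are separated by the embeddings of Theorem~\ref{thm:oai}, localized so that each vertex is charged only about $(\log n)/J$ times.

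In this section, implicit constants may depend on $H$.

\subsection{Preparing the graph}

We use three known results about a graph $G\in\cF_H$.
\begin{itemize}
\item $G$ has a tree decomposition of adhesion at most $q=q(H)$ whose torsos are $q$-almost-embeddable \cite{RS03}.
\item For any lengths, a Lipschitz map from a subset of $V$ into a Banach space extends to $V$, with its Lipschitz constant multiplied by $O(1)$ \cite{LN05}.
\item For any lengths and any $k$ terminals, some minor of $G$ with $O(k^4)$ vertices, with suitable lengths, contains the terminals and preserves their distances \cite{KNZ14}.
\end{itemize}
By the last two, it suffices to prove that $\cone(G)\le O((\log n\,\log\log n)^{1/3})$ when $G$ has at most $n$ vertices and $n$ is large.

We may also assume that all nonzero distances lie in $[1,n^4]$. To see this, for each integer $i$ define $\ell_i(e)=0$ if $\ell(e)<n^{i-2}$, and $\ell_i(e)=\min\{\ell(e),n^{i+1}\}$ otherwise. Then $\sum_i\ell_i\le5\ell$, while $d_{G,\ell_i}(x,y)\ge d(x,y)/2$ whenever $n^i\le d(x,y)<n^{i+1}$. It is thus enough to embed each $(G,\ell_i)$ and take the direct sum. After contraction and scaling, each of these has distances in the stated range.

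Finally, we balance the decomposition in the usual way \cite{Bod88}.

\begin{lemma}\label{lem:balance}
$G$ has a tree decomposition with $L=O(\log n)$ levels and adhesion at most $2q$ with the following property. For each node $t$, some $O(1)$-Lipschitz map $g_t:V\to\ell_1$ is noncontracting on $B_t\setminus A_t$.
\end{lemma}

\begin{proof}
Start with the decomposition from \cite{RS03}. Absorbing bags that are contained in a neighboring bag, we may assume that it has at most $n$ nodes. We split its tree recursively, maintaining subtrees with at most two boundary edges.

If the current subtree has at most one boundary edge, let $z$ be its centroid. Otherwise let $z$ be the node nearest the centroid on the path joining the inner ends of the two boundary edges. Create a node whose bag is the original bag of $z$ together with the intersection sets of the boundary edges. Its children come from the components left after deleting $z$. Each component again has at most two boundary edges, and sizes halve within two steps.

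The result is a tree decomposition in which $A_t$, for each nonroot $t$, is the union of the boundary intersection sets. Hence $|A_t|\le2q$, and $B_t\setminus A_t$ lies in an original bag. If each edge of the original torso is given its $d$-distance as length, the torso induces the metric $d$ on that bag. Embed it by Theorem~\ref{thm:oai} and extend to $V$ by \cite{LN05}.
\end{proof}

Fix this decomposition, with $L\ge2$, and let $\beta=O(1)$ be the padding parameter. Assume that $2^{J/2}\ge8\beta$.

\subsection{Shallow and deep pairs}

\begin{lemma}\label{lem:shallow}
There is an $\ell_1$-pseudometric $\nu_1\le O(\sqrt{J\log L})\,d$ that satisfies \eqref{eq:bag} for all shallow pairs.
\end{lemma}

\begin{proof}
Take $N=(2q)!+1$ particles and put $K=\sqrt{2J\ln(2L)}$. At every node $t$, update an aligned pair with the noise
\[
 \phi_t=\frac1K\sum_{j=1}^J\varepsilon_j\phi^{(j)} .
\]
Here $\phi^{(j)}$ is a noise of depth $j$ for $A_t$, and the $\varepsilon_j$ are independent fair signs. Let $\mu$ be the expectation of the pseudometric from Lemma~\ref{lem:scheme}.

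For any fixed pair, Hoeffding's inequality gives $\Pr[d_{\phi_t}>ud]\le2(2L)^{-u^2}$. Integrating over $u\ge1$ yields $\E(d_{\phi_t}-d)_+\le d/L$. Each list results from at most $L$ updates, so its expected excess is at most $2d$ by Lemma~\ref{lem:excess}(1). Therefore $\mu\le(w_N+2)d$ on edges, and hence everywhere.

Let $x,y\in B_t$ be shallow, with $r_t(x)>0$. Take the least $j\ge1$ with $d(x,y)>2^{-j}r_t(x)$. Then $j\le J$ and $2^{-j}r_t(x)\ge\frac12\min\{d(x,y),r_t(x)\}$. The two updated particles contribute at least $2d_{\phi_t}(x,y)$. Averaging over the other signs and using convexity gives
\[
 \mu(x,y)\ge\frac2K\E\,d_{\phi^{(j)}}(x,y)\ge\frac2K\cdot\frac12\cdot\frac14\cdot\frac{2^{-j}r_t(x)}{12\beta}.
\]
The last step uses Lemma~\ref{lem:noise} and the bound $\E|a+\lambda b|\ge|b|/4$ for $\lambda$ uniform in $[0,1]$. Take $\nu_1=96\beta K\mu$.
\end{proof}

\begin{lemma}\label{lem:deep}
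There is an $\ell_1$-pseudometric $\nu_2\le O(1+(\log n)/J)\,d$ with $\nu_2(x,y)\ge d(x,y)$ for all deep pairs.
\end{lemma}

\begin{proof}
For each integer $i$, put $\delta_i=2^{i+1-J}$ and take a padded partition with
\[
 \Delta_i=2\beta\delta_i\le2^{i-1-J/2}.
\]
A part $S$ is \emph{kept for $(t,i)$} if it contains a point $x_S\in B_t$ with $2^i\le r_t(x_S)<2^{i+1}$. For every kept part, define
\[
 F_{t,i,S}(v)=\min\Big\{1,\frac{d(v,V\setminus S)}{\delta_i}\Big\}\,\big(g_t(v)-g_t(x_S)\big).
\]
This map vanishes outside $S$. It is $O(1)$-Lipschitz because $S$ has diameter at most $2\beta\delta_i$. Let $F$ be the direct sum of all these maps, and put $\nu_2(x,y)=2\E\|F(x)-F(y)\|_1$.

Let $x,y\in B_t$ be deep, with $2^i\le r_t(x)<2^{i+1}$. Both points lie in $B_t\setminus A_t$, and $d(x,y)\le\delta_i$. The part $S$ containing $x$ is kept. With probability at least $1/2$ it contains $B(x,2\delta_i)$, and then the cutoff equals $1$ at both points. Hence $\nu_2(x,y)\ge\|g_t(x)-g_t(y)\|_1\ge d(x,y)$.

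For the upper bound, it suffices to show that each vertex $v$ lies in $O(1+(\log n)/J)$ kept parts. If $v$ lies in a part kept for $(t,i)$, then $d(v,x_S)\le\Delta_i<r_t(x_S)$. It follows that
\[
 v\in V_t\setminus A_t,\qquad 2^{i-1}\le r_t(v)<2^{i+2},\qquad d(v,B_t)\le2^{-J/2}r_t(v).
\]
So each $t$ accounts for at most three values of $i$. The nodes with $v\in V_t\setminus A_t$ form a path from the root, along which $r_t(v)$ is nonincreasing and lies in $[1,n^4]$. If $t^+$ follows $t$ on this path, then $r_{t^+}(v)\le d(v,B_t)$. Thus $r_t(v)$ drops by a factor of at least $2^{J/2}$ after each contributing node other than the last node of the path. There are at most $1+8(\log_2n)/J$ contributing nodes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
The pseudometric $\nu_1+\nu_2$ satisfies \eqref{eq:bag}. By Theorem~\ref{thm:glue},
\[
 \cone(G,\ell)\le O\Big(\sqrt{J\log\log n}+\frac{\log n}{J}\Big).
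\]
Take $J=\lceil(\log n)^{2/3}(\log\log n)^{-1/3}\rceil$, which satisfies $2^{J/2}\ge8\beta$ for large $n$. Both terms are then $O((\log n\,\log\log n)^{1/3})$.
\end{proof}

\begin{thebibliography}{GNRS04}
\small
\bibitem[AR98]{AR98} Y.~Aumann and Y.~Rabani. An $O(\log k)$ approximate min-cut max-flow theorem and approximation algorithm. \emph{SIAM J. Comput.}, 27(1), 1998.
\bibitem[Bod88]{Bod88} H.~L. Bodlaender. NC-algorithms for graphs with small treewidth. In \emph{WG}, 1988.
\bibitem[CJLV08]{CJLV08} A.~Chakrabarti, A.~Jaffe, J.~R. Lee, and J.~Vincent. Embeddings of topological graphs: Lossy invariants, linearization, and 2-sums. In \emph{FOCS}, 2008.
\bibitem[CKR10]{CKR10} E.~Chlamt\'a\v{c}, R.~Krauthgamer, and P.~Raghavendra. Approximating sparsest cut in graphs of bounded treewidth. In \emph{APPROX}, 2010.
\bibitem[Fil20]{Fil20} A.~Filtser. A face cover perspective to $\ell_1$ embeddings of planar graphs. In \emph{SODA}, 2020. arXiv:1903.02758.
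\bibitem[GNRS04]{GNRS04} A.~Gupta, I.~Newman, Y.~Rabinovich, and A.~Sinclair. Cuts, trees and $\ell_1$-embeddings of graphs. \emph{Combinatorica}, 24(2), 2004.
\bibitem[KLR19]{KLR19} R.~Krauthgamer, J.~R. Lee, and H.~Rika. Flow-cut gaps and face covers in planar graphs. In \emph{SODA}, 2019. arXiv:1811.02685.
\bibitem[KNZ14]{KNZ14} R.~Krauthgamer, H.~L. Nguyen, and T.~Zondiner. Preserving terminal distances using minors. \emph{SIAM J. Discrete Math.}, 28(1), 2014.
\bibitem[KPR93]{KPR93} P.~Klein, S.~Plotkin, and S.~Rao. Excluded minors, network decomposition, and multicommodity flow. In \emph{STOC}, 1993.
\bibitem[LLR95]{LLR95} N.~Linial, E.~London, and Y.~Rabinovich. The geometry of graphs and some of its algorithmic applications. \emph{Combinatorica}, 15(2), 1995.
\bibitem[LN05]{LN05} J.~R. Lee and A.~Naor. Extending Lipschitz functions via random metric partitions. \emph{Invent. Math.}, 160(1), 2005.
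\bibitem[LP13]{LP13} J.~R. Lee and D.~E. Poore. On the 2-sum embedding conjecture. In \emph{SoCG}, 2013.
\bibitem[LR10]{LR10} J.~R. Lee and P.~Raghavendra. Coarse differentiation and multi-flows in planar graphs. \emph{Discrete Comput. Geom.}, 43(2), 2010.
\bibitem[LS09]{LS09} J.~R. Lee and A.~Sidiropoulos. On the geometry of graphs with a forbidden minor. In \emph{STOC}, 2009.
\bibitem[Ope26a]{OAIa} OpenAI. Planar graph metrics embed into $L_1$ with constant distortion. Preprint, September 2026. \texttt{github.com/openai/math}, result 089.
\bibitem[Ope26b]{OAIb} OpenAI. $L_1$ embeddings of graphs of bounded treewidth. Preprint, September 2026. \texttt{github.com/openai/math}, result 089.
\bibitem[OS81]{OS81} H.~Okamura and P.~D. Seymour. Multicommodity flows in planar graphs. \emph{J. Combin. Theory Ser. B}, 31(1), 1981.
\bibitem[Rao99]{Rao99} S.~Rao. Small distortion and volume preserving embeddings for planar and Euclidean metrics. In \emph{SoCG}, 1999.
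\bibitem[RS93]{RS93} N.~Robertson and P.~D. Seymour. Excluding a graph with one crossing. In \emph{Graph Structure Theory}, Contemp. Math. 147, 1993.
\bibitem[RS03]{RS03} N.~Robertson and P.~D. Seymour. Graph minors. XVI. Excluding a non-planar graph. \emph{J. Combin. Theory Ser. B}, 89(1), 2003.
\end{thebibliography}

\end{document}
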